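\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2.5cm,bottom=2.5cm,right=2cm,left=2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sT}{\mathsf T}
\newcommand{\sd}{\mathsf d}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\rt}{\tilde r}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
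\newcommand{\step}[2]{\medskip\noindent\hspace*{1.5em}Step #1. \emph{#2}\par\smallskip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Asymptotic stability of travelling waves for the Gross-Pitaevskii equation in $\R^2$ for small speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the two-vortex travelling waves of small speed of the planar Gross-Pitaevskii equation are asymptotically stable in the energy space. The perturbation need not be symmetric or localized, and the velocity converges. We also show that the linearized operator has no embedded eigenvalue. The radiation, which may contain small travelling waves, is controlled by a Morawetz estimate. This estimate comes from an approximate convexity property of the Airy function of the stress tensor.
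\end{abstract}

\section{Introduction and statement of the results}

This paper is about the large time behaviour of solutions $u:\R_t\times\R^2_x\to\mathbb C$ of the Gross-Pitaevskii equation
\begin{equation}\tag{GP}
i\partial_tu+\Delta u+(1-|u|^2)u=0 .
\end{equation}
The Cauchy problem is globally well posed \cite{Ge} in the energy space
\[
\mathcal E:=\Big\{u\in H^1_{\rm loc}(\R^2),\ \frac12\int|\nabla u|^2+\frac14\int(1-|u|^2)^2<+\infty\Big\},
\]
on which we use the semi-distance $D_0(u,u'):=\|\nabla u-\nabla u'\|_{L^2}+\||u|-|u'|\|_{L^2}$. A travelling wave of velocity $v\in\R^2$ is a solution $Q(x-vt)$, so that
\[
iv\cdot\nabla Q-\Delta Q-(1-|Q|^2)Q=0 .
\]
For small speeds, Chiron and Pacherie built travelling waves from the two vortices $V_{\pm1}=q(r)e^{\pm i\theta}$, which are stationary solutions of (GP). They then proved that these waves are orbitally stable.

\begin{theorem}[\cite{CP1}, Theorem 1.1; \cite{CP2}, Proposition 1.2; \cite{CP3}]\label{thCP}
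For small $c>0$ there is a $C^1$ branch of travelling waves of velocity $-ce_2$,
\[
Q_c=V_1(\cdot-d_ce_1)V_{-1}(\cdot+d_ce_1)+o_{c\to0}(1),\qquad d_c=\frac{1+o_{c\to0}(1)}{c}.
\]
The momentum $\frac12\re\int i\nabla Q_c(\overline{Q_c}-1)$ equals $P_2(c)e_2$, with $P_2(c)\sim2\pi/c$ and $P_2'(c)\sim-2\pi/c^2$. Up to translations and phase shifts, $Q_c$ is the only minimizer of the energy at this momentum. Moreover, $\sup_{t\in\R}\inf_{X,\gamma}D_0(e^{-i\gamma}u(t,\cdot+X),Q_c)$ tends to $0$ with $D_0(u(0),Q_c)$.
\end{theorem}

For a small vector $v\neq0$, we write $Q_v$ for the rotation of $Q_{|v|}$ that has velocity $v$. Orbital stability leaves open whether a perturbed pair of vortices oscillates forever, whether its velocity drifts, or whether it settles down to a travelling wave. Our main result is that it always settles down.

\begin{theorem}\label{th1}
There exist $c_0,\mu_0>0$ with the following property. For $0<|v_0|<c_0$ and $\eps>0$, there is $\delta_0>0$ such that, if $u$ solves {\rm(GP)} with $u(0)\in\mathcal E$ and $D_0(u(0),Q_{v_0})\le\delta_0$, then there exist $v_+\in\R^2$ with $|v_+-v_0|\le\eps$ and $C^1$ functions $X(t),\gamma(t)$ for which $\tilde u(t):=e^{-i\gamma(t)}u(t,\cdot+X(t))$ satisfies, as $t\to+\infty$:
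\begin{enumerate}
\item[(i)] $X'(t)\to v_+$ and $\gamma'(t)\to0$;
\item[(ii)] $\tilde u(t)\to Q_{v_+}$ in $L^p_{\rm loc}(\R^2)$ for all $p<\infty$, and, weakly in $L^2(\R^2)$,
\[
\nabla\tilde u(t)\rightharpoonup\nabla Q_{v_+},\qquad1-|\tilde u(t)|^2\rightharpoonup1-|Q_{v_+}|^2;
\]
\item[(iii)] $\int_t^{t+1}\|\tilde u(s)-Q_{v_+}\|^2_{H^1(B_R)}\,ds\to0$ for all $R>0$, and
\[
\frac1t\int_t^{2t}\int_{|y|<\mu_0s}\Big(|\nabla\tilde u(s)-\nabla Q_{v_+}|^2+\big(|\tilde u(s)|^2-|Q_{v_+}|^2\big)^2\Big)dy\,ds\to0 .
\]
\end{enumerate}
\end{theorem}

In particular, all minimizers of the energy at large momentum are asymptotically stable. We do not describe the radiation outside the cone in (iii), and we do not treat speeds that are not small.

The proof needs a spectral result. The linearized equation is $\partial_tw+i\cL_vw=0$, with
\[
\cL_vw:=-\Delta w+iv\cdot\nabla w-(1-|Q_v|^2)w+2\re(\overline{Q_v}w)Q_v .
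\]
The operator $i\cL_v$ preserves the space $\cZ_v:=\Span_\R(iQ_v,\partial_{x_1}Q_v,\partial_{x_2}Q_v,\partial_{v_1}Q_v,\partial_{v_2}Q_v)$ and is nilpotent on it. We say that $w$ is \emph{harmonic of frequency} $\omega\in\R$ if $w(t)=w'\cos\omega t+w''\sin\omega t$ with $w',w''\in H^1_{\rm loc}(\R^2,\mathbb C)$. Throughout the paper,
\[
\kappa:=10^{-5}.
\]

\begin{theorem}\label{th2}
There exists $c_0>0$ such that the following holds for $0<|v|<c_0$. Let $w$ be harmonic, of any frequency, with $\partial_tw+i\cL_vw\in\cZ_v$ for all $t$. Suppose that, for all $t$ and some large $R$,
\[
\int_{|x|>R}|x|^{\kappa-1}\big(|\nabla(w/Q_v)|^2+\re^2(w/Q_v)\big)<+\infty .
\]
Then $w(t)\in\cZ_v$ for all $t$. In particular, $i\cL_v$ has no eigenvalue in $i\R\setminus\{0\}$.
\end{theorem}

The travelling waves of (GP) were computed by Jones and Roberts \cite{JR}. Their existence in the plane was proved in \cite{BS,BGS,CM,BR}, and at every subsonic speed in \cite{GLQW}. The set of minimizers is orbitally stable \cite{CM}, and the nondegeneracy and spectral stability of $Q_c$ are in \cite{CP2}. Asymptotic stability of travelling waves was known in dimension one, by the works of B\'ethuel, Gravejat and Smets \cite{BGSm,GS}; see also \cite{HM}. The first two follow the approach of Martel and Merle \cite{MM}, which has been carried out in the plane for the Zakharov-Kuznetsov equation \cite{CMPS}. In higher dimension, dispersive solutions of (GP) near the constants are studied in \cite{GNT1,GNT2}, and the linearized flow around one vortex, for equivariant data, in \cite{CGP,LSS}. To our knowledge, Theorem \ref{th1} is the first asymptotic stability result for a travelling wave of (GP) in dimension larger than one.

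The main difficulty is that there are planar travelling waves of arbitrarily small energy \cite{BGS}. The radiation therefore cannot be expected to disperse, and the cubic terms in a Morawetz identity \cite{Mo} do not decay. Absorbing them costs a small power. In this way we show that the local size of the perturbation near time $t_0$ is at most $S^\kappa$ times the mean flux of radiation at distance $S$ (Proposition \ref{propnear}). We then show that this flux is $O(S^{-\alpha})$ in the limit $t_0\to+\infty$, with $\alpha>\kappa$ (Proposition \ref{propfar}). Letting $S\to\infty$ gives the result.

The gain $S^{-\alpha}$ is the new point. Integrated in time, the stress tensor is symmetric and almost divergence free, so it is almost the cofactor matrix of a Hessian. After removing the lowest frequencies, it has nonnegative trace, and it is nonnegative except near the paths of the few points where the radiation is concentrated. These paths have small area. A subharmonic function whose Hessian is nonnegative outside a small set is almost convex (Lemma \ref{lemAiry}), and so the cubic terms cannot spoil the sign. This lemma is a quantitative relative of Alberti's rank one theorem \cite{Al}, and its proof uses the contact set argument of Alexandrov, Bakelman, Pucci and Jensen \cite{CC}. Divergence free positive tensors were used for other purposes by Serre \cite{Se}.

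In the proof of Theorem \ref{th2}, the sum of two radial multipliers is borrowed from the study of two convex obstacles \cite{La}, and the normalization from \cite{PV}. Embedded eigenvalues of one vortex were excluded for equivariant perturbations in \cite{CGP}, and propagating signs from infinity is a device of \cite{CGP2}. We need all angular modes.

Section \ref{s2} contains estimates on $Q_c$ and a linear multiplier identity. Theorem \ref{th2} is proved in section \ref{s3}. In section \ref{s4} we reduce the problem to a small solution of a forced equation. Section \ref{s5} gives the local estimate and section \ref{s6} the positivity of the stress tensor. Theorem \ref{th1} is proved in section \ref{s7}.

We write $\la f,g\ra:=\re\int f\bar g$, $\la x\ra:=(1+|x|^2)^{1/2}$, $\|\cdot\|_p$ for the $L^p(\R^2)$ norm, $B_R:=B(0,R)$ and $A:B:=\tr(A^TB)$. The function $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. The function $K\ge0$ is a smooth radial mollifier supported in $B_1$, and $K_\ell:=\ell^{-2}K(\cdot/\ell)$.

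\section{Preliminary results}\label{s2}

\subsection{Estimates on the travelling wave}

Let $Q=Q_c$, $d=d_c$, $X_\pm:=\pm de_1$, $r_\pm:=|x-X_\pm|$ and $\rt:=\min(r_+,r_-)$. The space $\cZ_v$, for $v=-ce_2$, is spanned by
\[
Z_0:=iQ,\quad Z_1:=\partial_{x_1}Q,\quad Z_2:=\partial_{x_2}Q,\quad Z_3:=c^2\partial_cQ,\quad Z_4:=c\,x^\perp\cdot\nabla Q .
\]

\begin{lemma}\label{lemQ}
Uniformly for small $c$, on $\{\rt\ge2\}$ and for $1\le k\le4$, we have $|Q|\gtrsim1$ and
\begin{gather*}
|\nabla Q/Q|+\rt\,|\nabla(\nabla Q/Q)|\lesssim\rt^{-1},\qquad|1-|Q||+|\nabla|Q||\lesssim\rt^{-1.9},\\
|Z_k/Q|\lesssim\rt^{-0.9},\qquad|\re(Z_k/Q)|+|\nabla(Z_k/Q)|\lesssim\rt^{-1.9}.
\end{gather*}
As $c\to0$, $Q(\cdot+X_\pm)\to V^\pm:=\pm V_{\pm1}$ in $C^2_{\rm loc}$, and locally uniformly
\[
(Z_1,Z_2,Z_3,Z_4)(\cdot+X_\pm)\to(\partial_{x_1}V^\pm,\partial_{x_2}V^\pm,\pm\partial_{x_1}V^\pm,\pm\partial_{x_2}V^\pm).
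\]
Finally, $|Q-1|\lesssim\la x\ra^{-0.9}$ and $|\nabla Q|\lesssim\la x\ra^{-1.9}$, with constants that are locally uniform in $c>0$.
\end{lemma}

\begin{proof}
Let $V$ be the product of the two vortices. By Lemma 3.8 of \cite{CP1} with $\sigma=0.95$, we have $Q-V=o(1)$ in $C^2(\{\rt\le3\})$, and $Q=Ve^\Psi$ on $\{\rt\ge2\}$ with
\[
\rt^{0.95}|\Psi|+\rt^{1.95}(|\re\Psi|+|\nabla\Psi|)+\rt^{2.95}(|\nabla\re\Psi|+|\nabla^2\Psi|)=o(1).
\]
By Lemma 4.6 there, $Z_3/V+(1+o(1))\partial_dV/V$ is $o(1)$ in the same norm. Lemmas 2.1 to 2.3 and 2.6 there give $|\nabla^j\log V|\lesssim\min(1,d/\rt)\rt^{-j}$ for $j=1,2$, $1-|V|\lesssim\rt^{-2}$, $|\partial_dV/V|+\rt|\nabla(\partial_dV/V)|\lesssim\rt^{-1}$ and $|\nabla|V||+|\partial_d|V||\lesssim\rt^{-3}$. The lemma follows; for $Z_4$ we also use $c|x|\lesssim1+c\rt$.
\end{proof}

\subsection{A multiplier identity}\label{ssmult}

Consider the equation linearized around $1$, for $W=a+ib$ and $G=G_1+iG_2$:
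\begin{equation}\label{lin}
i\partial_tW+\Delta W-2a=G,\qquad\text{that is,}\qquad\partial_ta=-\Delta b+G_2,\quad\partial_tb=\Delta a-2a-G_1 .
\end{equation}
We define
\begin{gather*}
e(W):=a^2+|\nabla a|^2+|\nabla b|^2,\qquad\Lambda(W):=2a^2+|\nabla a|^2-|\nabla b|^2,\\
T(W):=\nabla a\otimes\nabla a+\nabla b\otimes\nabla b+\tfrac12\big(\Lambda(W)-\Delta(a^2)\big)\Id .
\end{gather*}
A direct computation gives
\begin{equation}\label{linmom}
\partial_t(a\nabla b)+\dv T(W)=G_2\nabla b-a\nabla G_1 .
\end{equation}
In polar coordinates, let $a^0$ be the mean of $a$ on circles, $a^\perp:=a-a^0$, $\nabla_\theta:=r^{-1}\partial_\theta$ and $a^\flat(r):=r^{-2}\int_0^ra^0(s)s\,ds$. We shall use Wirtinger's inequality $\int(b^\perp)^2d\theta\le r^2\int|\nabla_\theta b|^2d\theta$, and Hardy's inequality $\int g(a^\flat)^2\le\int ga^2$, valid for $g\ge0$ radial and nonincreasing.

To a radial weight $h$ we associate $f(r):=rh(r)$ and the operator
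\[
\cK b:=\frac12\Big(hb^\perp-\int_r^\infty h\,\partial_rb^0\Big).
\]
It vanishes on constants, and
\begin{equation}\label{Kform}
\nabla\cK b=\tfrac12(h\nabla b+b^\perp\nabla h),\qquad\cK^*a=\tfrac12(ha+rh'a^\flat),\qquad\la a,\cK b\ra=\frac12\int h\,(ab^\perp-ra^\flat\partial_rb^0).
\end{equation}
Suppose that $|h|+r|h'|\lesssim\bar h$, with $\bar h$ radial and nonincreasing. Let $A_0:=B_1$ and $A_j:=B_{2^j}\setminus B_{2^{j-1}}$. The inequalities of Wirtinger and Hardy, the dual of the latter, and the Sobolev inequality on each $A_j$ give
\begin{equation}\label{Kbd}
\begin{gathered}
|\la a,\cK b\ra|\lesssim\|\bar h^{1/2}a\|_2\|\bar h^{1/2}b\|_2,\qquad\|\cK^*a\|_2\lesssim\|\bar ha\|_2,\qquad\|\cK b\|_2\lesssim\min(\|\bar hb\|_2,\|r\bar h\nabla b\|_2),\\
\int|\nabla\cK b|^2d\theta\lesssim\bar h^2\int|\nabla b|^2d\theta,\qquad\|\cK b\|_8\lesssim\sum_{j\ge0}2^{j/4}\|\bar h\nabla b\|_{L^2(A_j)} .
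\end{gathered}
\end{equation}
For a vector field $Y=hx+Y_1$, equations \eqref{lin} and \eqref{linmom} yield
\begin{equation}\label{mult}
\frac d{dt}\la a,Y\cdot\nabla b+\cK b\ra=B_h(W)+\int DY_1:T(W)+\Sigma(G),
\end{equation}
where
\begin{align*}
B_h(W)&:=\int D(hx):T(W)+\la\nabla b,\nabla\cK b\ra+\la\Delta a-2a,\cK^*a\ra,\\
\Sigma(G)&:=\la G_2,Y\cdot\nabla b+\cK b\ra-\la a,Y\cdot\nabla G_1+\cK G_1\ra .
\end{align*}
We use two kinds of weights. For $\rho\ge1$, let $f_\rho(r):=C\int_0^{r/\rho}(1-s^2)_+^4ds$, with $C$ such that $f_\rho=1$ for $r\ge\rho$, and let $h_\rho:=f_\rho/r$. Also let $h_*:=\la r\ra^{\kappa-1}$ and $f_*:=rh_*$, so that $f_*'\ge\kappa h_*$. In both cases $f$ is increasing and concave, so $0\le f'\le h$, and $h$ is a decreasing convex function of $r^2$. Moreover $|h'|+r|h''|\lesssim h^\sharp$, where $h^\sharp:=(\rho+r)^{-2}$ in the first case and $h^\sharp:=\la r\ra^{\kappa-2}$ in the second.

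\begin{lemma}\label{lemB}
Let $e_{\rm rad}(W):=2a^2+3(\partial_ra)^2+(\partial_rb)^2$. For $h=h_\rho$ or $h=h_*$, we have $|B_h(W)|\lesssim\int h\,e(W)$ and
\[
B_h(W)\ge\frac12\int\big(f'e_{\rm rad}(W)+h|\nabla_\theta W|^2\big)-C\Big(\int h^\sharp a^2\Big)^{1/2}\Big(\int h^\sharp|\nabla a|^2\Big)^{1/2}.
\]
For $h=h_*\chi(r/S)$, $S\ge1$, the lower bound holds with the first integral taken on $B_S$, the other two on $B_{2S}$, and an additional error $O(S^{\kappa-1}\int_{B_{2S}}e(W))$.
\end{lemma}

\begin{proof}
The matrix $D(hx)$ has eigenvalue $f'$ in the radial direction and $h$ in the angular one. We insert \eqref{Kform}, use $ra^0=(r^2a^\flat)'$, and integrate by parts:
\begin{align*}
B_h(W)=\int\Big[&\frac{f'}2e_{\rm rad}(W)+\Big(h+\frac{f'}2\Big)|\nabla_\theta a|^2+\Big(h-\frac{f'}2\Big)|\nabla_\theta b|^2-\frac{\Delta h}4(b^\perp)^2+\frac{r^3}2\Big(\frac{h'}r\Big)'(a^\flat)^2\Big]\\
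&+O\Big(\int(|h'|+r|h''|)(|a|+|a^\flat|)|\nabla a|\Big).
\end{align*}
We have $(h'/r)'\ge0$ by convexity in $r^2$, and $r^2\Delta h=rf''+h-f'\le h-f'$. Since $h-\frac{f'}2-\frac{h-f'}4\ge\frac h2$, the inequalities of Wirtinger and Hardy give all the claims.
\end{proof}

For weights that are not compactly supported, \eqref{mult} is obtained by truncating with $\chi(r/S)$ and letting $S\to\infty$. This is legitimate as soon as $\int h\,e(W)<\infty$ and the source terms converge.

\section{Absence of embedded eigenvalues}\label{s3}

\subsection{The case of one vortex}

Let $V=V_1=q(r)e^{i\theta}$, where $q,q'>0$, $q\sim q'(0)r$ at $0$, and $1-q=O(r^{-2})$, $q'=O(r^{-3})$ at infinity. Let $\cL_V$ be the linearized operator at $V$ and $\cZ_V:=\Span_\R(iV,\partial_{x_1}V,\partial_{x_2}V)\subset\ker\cL_V$. By Theorem 1.2 of \cite{DFK}, if $\cL_Vw=0$ and $\int|\nabla w|^2+(1-q^2)|w|^2+\re^2(\bar Vw)<\infty$, then $w\in\cZ_V$.

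\begin{lemma}\label{lemV}
Let $w=V\psi$ be harmonic of frequency $\omega$, with $\partial_tw+i\cL_Vw\in\cZ_V$ and $\int_{2<r<\rho}|\nabla\psi|^2+\re^2\psi=O(\rho)$. If $\omega\ne0$, suppose also that each angular Fourier coefficient $a_k$ of $\re\psi$ satisfies $\int_2^\rho|a_k|^2r\,dr=o(\rho)$. Then $w(t)\in\cZ_V$.
\end{lemma}

\begin{proof}
We first remove the right-hand side. If $\omega\neq0$, we subtract from $w$ a harmonic function with values in $\cZ_V$, which preserves the hypotheses. If $\omega=0$, then $\cL_Vw=m_0V-im\cdot\nabla V$, and the mean of $|w|$ on $\{\rho<r<2\rho\}$ is $O(\rho^{1/2})$. Testing against $\chi(r/\rho)\partial_{x_j}V$ and letting $\rho\to\infty$ gives $m=0$, because $\la i\partial_{x_1}V,\chi(r/\rho)\partial_{x_2}V\ra\to\pi$. Testing against $\chi(r/\rho)V$ then gives $m_0\rho^2=O(\rho^{3/2})$, so $m_0=0$.

We may now take $\omega\ge0$ and treat one mode at a time:
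\[
\psi=\sa(r)\cos(k\theta-\omega t+\theta_0)-i\,\sbb(r)\sin(k\theta-\omega t+\theta_0),\qquad k\in\mathbb Z,
\]
with $\sa,\sbb$ real and $V\psi$ smooth. With $\mathsf Dg:=(rq^2)^{-1}(rq^2g')'$, the equation reads
\begin{equation}\label{ode}
\mathsf D\sa=\Big(\frac{k^2}{r^2}+2q^2\Big)\sa+\Big(\omega-\frac{2k}{r^2}\Big)\sbb,\qquad\mathsf D\sbb=\frac{k^2}{r^2}\sbb+\Big(\omega-\frac{2k}{r^2}\Big)\sa .
\end{equation}

\step1{The case $\omega=0$.}
If $k=0$, regularity at the origin shows that $\sbb$ is constant, and that $\sa$ is zero or grows exponentially. So $\sa=0$. If $k\neq0$, then for large $r$ the function $N:=\sa^2+\sbb^2$ satisfies
\[
\tfrac12\mathsf DN\ge\sa'^2+\sbb'^2+\sa^2+\tfrac34r^{-2}N .
\]
The functions $r^{\pm6/5}$ are supersolutions of $\mathsf D-\frac32r^{-2}$ for large $r$, and $\liminf r^{-6/5}N=0$ by hypothesis. Hence $N\lesssim r^{-6/5}$ by the maximum principle. Integrating the inequality against cutoffs, we find that the mode has finite norm in the sense of \cite{DFK}, so it lies in $\cZ_V$.

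\step2{The case $\omega>0$.}
At infinity the matrix of \eqref{ode} is $\left(\begin{smallmatrix}2&\omega\\\omega&0\end{smallmatrix}\right)+O(r^{-2})$. The limit has one eigenvalue of each sign, both eigenvectors have a nonzero first entry, and the entries for the positive eigenvalue have the same sign. By Levinson's theorem, there is a basis made of two oscillating solutions of size $r^{-1/2}$, one growing and one decaying solution. Our hypothesis leaves only the last one. Suppose the mode is not zero. Up to a sign, $\sa,\sbb>0$ and $\sa',\sbb'<0$ for large $r$.

Let $r_0:=\sqrt{2k/\omega}$ if $k>0$ and $r_0:=0$ otherwise. For $r>r_0$ all coefficients in \eqref{ode} are nonnegative. So these four signs persist down to $r_0$, and $rq^2\sa'$ is increasing on $]r_0,\infty[$.

If $k\le0$, this gives $\sa\gtrsim r^{-2}$ near $0$, whereas $q\sa$ is bounded.

If $k\ge2$, then $|\omega-2k/r^2|\le k^2/r^2$ on $]0,r_0]$, so $\mathsf D(\sa^2+\sbb^2)\ge0$ there. The quantity $rq^2(\sa\sa'+\sbb\sbb')$ vanishes at $0$, hence it is nonnegative at $r_0$. This contradicts the signs.

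If $k=1$, we use the solution $(q'/q,1/r)$ of \eqref{ode} with $\omega=0$, which comes from translations. Write $\sa=Aq'/q$ and $\sbb=B/r$. Then $A,B$ are smooth up to $0$, $A-B=O(r^2)$, and
\[
(rq'^2A')'=qq'\Big(\frac2{r^2}(A-B)+\omega B\Big),\qquad\Big(\frac{q^2}rB'\Big)'=qq'\Big(\frac2{r^2}(B-A)+\omega A\Big).
\]
Multiply by the negative parts $A^-$ and $B^-$, which vanish on $[r_0,\infty[$, and add:
\[
\int_0^{r_0}rq'^2|(A^-)'|^2+\frac{q^2}r|(B^-)'|^2=-\int_0^{r_0}qq'\Big[\frac2{r^2}(A^--B^-)^2+\Big(\frac2{r^2}-\omega\Big)(A^+B^-+A^-B^+)+2\omega A^-B^-\Big].
\]
The right-hand side is nonpositive, so $A,B\ge0$ everywhere. But integrating the sum of the two equations over $]0,\infty[$ gives $\omega\int qq'(A+B)\,dr=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}

Suppose that there are counterexamples $w$ along a sequence $c\to0$, with $v=-ce_2$. We write $w=w'\cos s+w''\sin s$ with $s=\omega t$ (and $w''=0$ if $\omega=0$). In this subsection all integrals and norms include an average over $s\in[0,2\pi]$, so the left-hand side of \eqref{mult} disappears. Constants do not depend on $c$ or $\omega$.

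\step1{Normalization.}
Let $\psi:=w/Q$. Let $\beta_\pm(w)$ be the mean of $\im\psi$ against a fixed smooth radial probability density supported in $\{2<r_\pm<3\}$, and put $w^\pm:=w-i\beta_\pm(w)Q$ and $\psi^\pm:=w^\pm/Q$. Consider the four linear forms $w\mapsto\la w^\pm,\chi(r_\pm)\partial_{x_j}V^\pm(\cdot-X_\pm)\ra$. By Lemma \ref{lemQ}, their matrix on $Z_1,\dots,Z_4$ has an invertible limit. Subtracting from $w$ a harmonic function with values in $\cZ_v$, we may assume that they vanish on $w$. Then
\begin{equation}\label{eqwpm}
\partial_tw+i\cL_vw=\sum_{k=0}^4m_kZ_k,\qquad\partial_tw^\pm+i\cL_vw^\pm=m_0^\pm Z_0+\sum_{k=1}^4m_kZ_k,
\end{equation}
where $m_0^\pm=m_0-\partial_t\beta_\pm(w)$. We apply $\beta_\pm$ and the four forms to the second equation and obtain
\[
|m|:=|m_0^+|+|m_0^-|+\sum_{k=1}^4|m_k|\lesssim\sum_\pm\|w^\pm\|_{L^2(r_\pm<3)} .
\]
Let $\mathfrak e:=|\nabla\psi|^2+\re^2\psi$ on $\{\rt\ge2\}$ and $\mathfrak e:=|\nabla w^\pm|^2+|w^\pm|^2$ on $\{r_\pm<2\}$. We normalize $w$ by
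\begin{equation}\label{normal}
\sup_{\rho\ge1}\frac1\rho\int_{\rt<\rho}\mathfrak e+c^{1/2}\int\la\rt\ra^{\kappa-1}\mathfrak e=1 .
\end{equation}
The left-hand side is finite by hypothesis, and nonzero since $w\notin\cZ_v$. The functions $w^\pm(\cdot+X_\pm)$ are then bounded in $H^1_{\rm loc}$.

\step2{Reduction to \eqref{lin}.}
Fix $R$ large and let $\zeta:=1-\chi(\rt/R)$. Define $W=a+ib$ by $W:=\psi$ on $\{\rt\ge2R\}$ and $W:=i\beta_\pm(w)+\zeta\psi^\pm$ on $\{r_\pm\le2R\}$. By Poincar\'e's inequality, $e(W)$ obeys the bounds \eqref{normal} up to a constant independent of $R$. Let
\[
\nu:=\sum_\pm\|w^\pm\|_{L^2(r_\pm<2R)}+\|\la\rt\ra^{-3/4}a\|_2\le C_R .
\]
We have
\[
\cL_v(Q\psi)=Q\Big(-\Delta\psi-2\frac{\nabla Q}Q\cdot\nabla\psi+iv\cdot\nabla\psi+2|Q|^2\re\psi\Big).
\]
So, by Lemma \ref{lemQ}, $W$ solves \eqref{lin} with
\[
G=-m_0+2\nabla\zeta\cdot\nabla\psi-iA\cdot\nabla W+\cV+g .
\]
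Here $A=2\im(\nabla Q/Q)-v$ on $\{\rt\ge3\}$, extended so that $|A+v|\lesssim\la\rt\ra^{-1}$ and $|\nabla A|\lesssim\la\rt\ra^{-2}$. The function $\cV=-\zeta\sum_{k\ge1}m_k\im(Z_k/Q)$ is real, with $|\cV|+\la\rt\ra|\nabla\cV|\lesssim|m|\la\rt\ra^{-0.9}$, and
\[
|g|\lesssim1_{\rt\ge R}\,\rt^{-1.9}e(W)^{1/2}+C_R|m|\la\rt\ra^{-1.9}+C_R\sum_\pm1_{r_\pm\le2R}|w^\pm| .
\]

\step3{The multiplier inequality.}
For $\rho\ge1$, we add the identities \eqref{mult} centered at $X_+$ and at $X_-$, both with $h=h_\rho+c^{1/2}h_*$. Thus $Y=\sum_\pm h(r_\pm)(x-X_\pm)+Y_1$, and $\cK$ is the sum of two operators. We make two choices:
\[
\text{(I)}\quad Y_1=0,\ \ \eps:=1;\qquad\qquad\text{(II)}\quad Y_1=\sum_\pm\mp(1-f_\rho(r_\pm))e_1,\ \ \eps:=\rho^{-1/4}+c^{1/4},\ \ \rho<d .
\]
In case (II), $Y_1$ cancels at each vortex the field centered at the other one, up to $O(c^{1/4})$. (It is singular only where $W$ is constant.) In both cases $|Y|\lesssim\eps\la\rt\ra^{1/4}$, $|DY|\lesssim\sum_\pm h(r_\pm)\lesssim\eps\la\rt\ra^{-3/4}$ and $h^\sharp\lesssim\eps\la\rt\ra^{-3/2}$. By \eqref{Kbd} and \eqref{normal},
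\[
\|\cK b\|_8+\|\nabla\cK b\|_2+\|DY\,e(W)^{1/2}\|_2\lesssim\eps,\qquad\|\cK^*a\|_2\lesssim\eps\min(1,\nu).
\]
The real constant $m_0$ does not contribute to $\Sigma(G)$. Summing over dyadic values of $\rt$, we get
\[
\|g\|_{8/7}+\|g\|_2+\int\la\rt\ra^{1/4}|g|\,e(W)^{1/2}\lesssim R^{-1/2}+C_R\nu,\qquad\|\cV\la\rt\ra^{-1/5}\|_2+\int\la\rt\ra^{1/4}|\nabla\cV||a|\lesssim\nu .
\]
Since $h(r_\pm)\lesssim\eps\la\rt\ra^{-3/4}$, the first bound in \eqref{Kbd} gives $|\la a,\cK\cV\ra|\lesssim\eps\nu$. Hence $|\Sigma(\cV+g)|\lesssim\eps(R^{-1/2}+C_R\nu)$. The transport term contributes only through commutators:
\[
\Sigma(-iA\cdot\nabla W)=\big\la a,(\dv A)(Y\cdot\nabla b+\cK b)+[A\cdot\nabla,Y\cdot\nabla]b+A\cdot\nabla\cK b\big\ra-\la\cK^*a,A\cdot\nabla b\ra .
\]
The constant part $-v$ of $A$ gives $O(c\int\la\rt\ra^{\kappa-1}e(W))=O(c^{1/2})$, and $A+v$ gives $O(\eps\nu)$. The error in Lemma \ref{lemB} is also $O(\eps\nu)$. Therefore, with $f=f_\rho+c^{1/2}f_*$ and polar coordinates centered at $X_\pm$,
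\begin{equation}\label{main2}
\frac12\sum_\pm\int\big(f'e_{\rm rad}(W)+h|\nabla_\theta W|^2\big)+\int DY_1:T(W)+\Sigma(2\nabla\zeta\cdot\nabla\psi)\le Cc^{1/2}+\eps(CR^{-1/2}+C_R\nu).
\end{equation}
We also have $|\Sigma(2\nabla\zeta\cdot\nabla\psi)|\le C_R\eps$.

\step4{Along a subsequence, $w^\pm(\cdot+X_\pm)\to0$ in $L^2_{\rm loc}$.}
If $|\omega|\to\infty$, this follows from \eqref{eqwpm}, which bounds $\omega w^\pm$ in $H^{-1}_{\rm loc}$. Otherwise we may assume that $\omega$ converges. By elliptic regularity, $w^\pm(\cdot+X_\pm)$ converges in $H^1_{\rm loc}$ to some $\hat w^\pm$. This limit solves the equation of Lemma \ref{lemV} at $V^\pm$ and has the required growth. (If the limit frequency is $0$, we argue at each fixed $s$. The case of $V^-$ reduces to that of $V_1$ by a reflection.) Let us check the last hypothesis of the lemma. Denote by $\hat W=\hat a+i\hat b$ the local limit of $W-i\beta_\pm(w)$.

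Choice (I) with $\rho=1$ gives $\int\la r\ra^{-1}|\nabla_\theta\hat W|^2<\infty$, so $\int f_\rho'|\nabla_\theta\hat W|^2\to0$ as $\rho\to\infty$. For choice (II), we have near $X_\pm$
\[
DY_1:T(W)=\pm\tfrac12f_\rho'\cos\theta\,\big(e_{\rm rad}(W)-\Delta(a^2)\big)+O(f_\rho'|\nabla_\theta W||\nabla W|).
\]
After an integration by parts, the term $\Delta(a^2)$ contributes $O(\rho^{-1}\ln(1+\rho))$. We let $c\to0$ and then $\rho\to\infty$ in \eqref{main2}, and find
\[
\int f_\rho'\,(1\pm\cos\theta)\,\hat a^2\to0 .
\]
For any $\eta>0$, a Fourier coefficient of $\hat a$ satisfies $|\hat a_k|^2\lesssim\eta\int\hat a^2d\theta+\eta^{-2}\int(1\pm\cos\theta)\hat a^2d\theta$. Since $\int_{B_\rho}\hat a^2=O(\rho)$, the hypothesis follows. Thus $\hat w^\pm\in\cZ_{V^\pm}$, and the conditions of step 1 force $\hat w^\pm=0$.

\step5{Conclusion.}
We now have $\nu\to0$ and $m\to0$. We use choice (I); all the $o(1)$ below are uniform in $\rho\ge1$, at fixed $R$. Let $S^\pm:=\re(\nabla w^\pm\otimes\nabla\overline{w^\pm})$. In $\Sigma(2\nabla\zeta\cdot\nabla\psi)$, the terms that contain $a$ or $\psi^\pm$ without derivative are $o(1)$, and so is the term with $\cK b$, after an integration by parts. Since $|Q|=1+O(R^{-1.9})$ on the support of $\nabla\zeta$,
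\[
\Sigma(2\nabla\zeta\cdot\nabla\psi)=\sum_\pm\int_{r_\pm<2R}(\nabla\zeta^2\otimes Y):S^\pm+O(R^{-1})+o(1).
\]
By \eqref{eqwpm}, $i\partial_tw^\pm+\Delta w^\pm\to0$ in $L^2(r_\pm<3R)$. The momentum identity of the free Schr\"odinger equation, averaged in time, then gives $\int_{r_\pm<2R}D((1-\zeta^2)Y):S^\pm=o(1)$. So the last sum equals $\sum_\pm\int_{r_\pm<2R}(1-\zeta^2)DY:S^\pm+o(1)$. As $DY\ge\sum_\pm f'(r_\pm)\Id$, this supplies the part of $\mathfrak e$ that is missing from $e(W)$, and \eqref{main2} becomes
\[
\sum_\pm\int(f_\rho'+c^{1/2}f_*')(r_\pm)\,\mathfrak e\le CR^{-1/2}+o(1).
\]
Taking the supremum over $\rho$ contradicts \eqref{normal} if $R$ is large. This proves Theorem \ref{th2}. The assertion on eigenvalues follows because $i\cL_v$ is nilpotent on $\cZ_v$.\qed

\section{Reduction to a small solution}\label{s4}

From now on $v_0$ is fixed and $c:=|v_0|$. Constants may depend on $v_0$, unless they are called absolute.

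\subsection{Modulation}

Let $R\gg d_c$ be a large radius, to be fixed in section \ref{s5}. For $v$ near $v_0$, the function
\[
\tilde Q_v(y):=1+(1-\chi(|y|/R))(Q_v(y)-1)
\]
does not vanish, and $|\nabla\tilde Q_v|\lesssim1_{|y|\ge R}\la y\ra^{-1.9}$ uniformly in $R$. Choose five real linear forms $\ell_0,\dots,\ell_4$, given by functions in $C_c^\infty(B_{3R})$, that are independent on $\cZ_{v_0}$. We take $\ell_0$ supported in $\{|y|>2R\}$, with $\ell_0(iQ_{v_0})\ne0$.

\begin{lemma}\label{lemmod}
Let $\delta>0$ be small. If $D_0(u(0),Q_{v_0})$ is small enough, there exist $C^1$ functions $\gamma,X,v$ on $\R$ such that
\[
w(t,y):=e^{-i\gamma(t)}u(t,y+X(t))-Q_{v(t)}(y)
\]
satisfies $\ell_k(w)=0$ for $0\le k\le4$. Set $y:=x-X(t)$ and
\[
U(t,x):=1+\frac{w(t,y)}{\tilde Q_{v(t)}(y)},\qquad n:=|U|^2-1,\qquad\nu(t):=\|w(t)\|_{L^2(B_{3R})} .
\]
Then, for all $t$ and all $R'\ge3R$,
\begin{gather}
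|v-v_0|+\|\nabla U\|_2+\|n\|_2\le\delta,\qquad|\gamma'|+|X'-v|+|v'|\le C_R\,\nu,\label{modbd}\\
\|w\|^2_{H^1(B_{R'})}\le C_{R'}\int_{|y|<R'}(|\nabla U|^2+n^2).\label{wloc}
\end{gather}
\end{lemma}

\begin{proof}
If $D_0(u,Q_{v_0})$ is small, then $u-Q_{v_0}$ is close to a constant in $H^1$ of any fixed ball. This constant is small, because $|u|-|Q_{v_0}|$ is small and $Q_{v_0}$ has a zero. So Theorem \ref{thCP} and the implicit function theorem provide $\gamma,X,v$, for which $w$ is small in $H^1_{\rm loc}$ and $D_0(Q_v+w,Q_v)$ is small. They are $C^1$ since $u\in C^1(\R,H^{-1}_{\rm loc})$. We have
\begin{equation}\label{eqw}
\partial_tw+i\cL_vw=-i\gamma'(Q_v+w)+(X'-v)\cdot\nabla(Q_v+w)-v'\cdot\partial_vQ_v+O(|w|^2+|w|^3),
\end{equation}
and applying the $\ell_k$ bounds the derivatives of the parameters.

For $|y|\ge2R$ we have $U=(Q_v+w)/Q_v$. Hence $|\nabla U|\lesssim|\nabla w|+|U-1||\nabla Q_v|$ and $|n|\lesssim||Q_v+w|^2-|Q_v|^2|$. These functions are small in $L^2$, by the decay of $\nabla Q_v$, the local smallness of $w$ and the Gagliardo-Nirenberg inequality for $|Q_v+w|-|Q_v|$. Finally, by Poincar\'e's inequality and $||U|-1|\le|n|$, the square of the distance in $H^1(|y|<R')$ from $U$ to some constant $e^{i\theta_0}$ is bounded by the right-hand side of \eqref{wloc}. Here $\theta_0$ is small, and $\ell_0(w)=0$ bounds $\theta_0^2$ by the same quantity.
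\end{proof}

In particular $|X'|\le2c$ for small $\delta$. We measure the local size of $U$ by
\[
\sE(t,\cdot):=\la\cdot\ra^{-10}*(|\nabla U|^2+n^2),\qquad\sd(t,x):=\inf_{\theta_0}\|U(t)-e^{i\theta_0}\|_{L^2(B(x,2))} .
\]
As above, $U$ is within $C\sE(x)^{1/2}$ of a constant of modulus one in $H^1(B(x,2))$. Therefore $\sd\lesssim\sE^{1/2}\lesssim\delta$, and $\|nU\|_{L^2(B(x,2))}\lesssim\sd(x)$ by the Gagliardo-Nirenberg inequality. Also $\sd(x)\lesssim\|w\|_{L^2(B(y,2))}$.

The function $U$ solves a forced equation
\begin{equation}\label{eqU}
i\partial_tU+\Delta U-nU=\cV U+\mathfrak f,\qquad\cV\text{ real}.
\end{equation}
Indeed, for $|y|\ge2R$ the left-hand side equals
\[
\gamma'U+i\,\frac{(X'-v)\cdot\nabla Q_v-v'\cdot\partial_vQ_v}{Q_v}\,U-2\frac{\nabla Q_v}{Q_v}\cdot\nabla U+(|Q_v|^2-1)nU,
\]
and for $|y|\le2R$ it equals $-2(\nabla\tilde Q_v/\tilde Q_v)\cdot\nabla U+O_R(|w|+|w|^3+\nu)$. We let $\cV-\gamma'$ be the real part of the coefficient of $U$ in the second term, multiplied by $1-\chi(|y|/R)$. By Lemma \ref{lemQ}, $|\cV-\gamma'|\le C_R\nu\la y\ra^{-0.9}$, and
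\begin{equation}\label{Fbd}
\sF(t,x):=\|\mathfrak f\|_{L^2(B(x,2))}+\sup_{B(x,2)}|\nabla\cV|\le\la y\ra^{-1.9}\big(C1_{|y|\ge R/2}\,\sE^{1/2}+C_R(\sd+\nu)\big),
\end{equation}
where $C$ does not depend on $R$.

\subsection{The conservation laws}

The function $U$ may vanish, but $K*U$ has modulus close to $1$. Let $\varphi$ be a continuous determination of its argument on $\R\times\R^2$, and write
\[
U=e^{i\varphi}(1+z),\qquad z=a+iz_2,\qquad b:=\varphi+z_2,\qquad W:=a+ib,\qquad j[U]:=\im(\bar U\nabla U).
\]
We denote by $O_3$ any function whose $L^1(B(x,1))$ norm is $\lesssim\sd(x)\sE(x)$ for all $x$.

\begin{lemma}\label{lemstr}
The following hold for small $\delta$, with absolute constants, all norms being taken on $B(x,1)$.
\begin{enumerate}
\item[(a)] $\|z\|_{L^2}+\|\nabla\varphi\|_{C^1}\lesssim\sd(x)$, $\|z\|_{H^1}\lesssim\sE(x)^{1/2}$, and $\sE\simeq\la\cdot\ra^{-10}*e(W)$.
\item[(b)] $\partial_t\varphi=\varpi-\cV+O(\sF)$, and $W$ solves \eqref{lin} with $G=\cV+N+g$, where $\|\varpi\|_{L^\infty}\lesssim\sd(x)$, $\|N\|_{L^2}\lesssim\sE(x)$ and $\|g\|_{L^2}\lesssim\sF(x)$.
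\item[(c)] $\frac12\partial_tn+\Delta b=-\dv J+\im(\bar U\mathfrak f)$, where $\|J\|_{L^1}\lesssim\sE(x)$.
\item[(d)] The field $p:=\frac12(j[U]-\nabla(b-az_2))$ equals $a\nabla b+O_3$. There is a symmetric tensor $\sT=T(W)+O_3$ such that
\[
\partial_tp+\dv\sT=F_1+\nabla F_2,\qquad\|F_1\|_{L^1}+\|F_2\|_{L^1}\lesssim\sF(x)\sE(x)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first bounds in (a) follow from the comparison of $U$ with a constant. We have $e^{-i\varphi}\nabla U=\nabla W+iz\nabla\varphi$ and $n=2a+|z|^2$. So $e(W)$ and $|\nabla U|^2+n^2$ are comparable up to a term $O_3$, which is absorbed after convolution with $\la\cdot\ra^{-10}$.

For (b), $\partial_t\varphi=\im(K*\partial_tU/K*U)$ has the stated form with $\varpi:=\re(K*(\Delta U-nU)/K*U)$. Inserting $U=e^{i\varphi}(1+z)$ in \eqref{eqU} gives \eqref{lin} with $g=e^{-i\varphi}\mathfrak f+O(\sF)z$ and
\[
N:=\varpi z-2i\nabla\varphi\cdot\nabla z-iz\Delta\varphi+|\nabla\varphi|^2(1+z)+|z|^2+nz .
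\]
Statement (c) is the conservation of mass, with $J:=j[U]-\nabla b=n\nabla\varphi+a\nabla z_2-z_2\nabla a$. This formula also gives $p=a\nabla b+\frac12|z|^2\nabla\varphi$.

The conservation of momentum, valid for $H^1_{\rm loc}$ solutions by mollification, reads
\begin{equation}\label{momU}
\partial_tj[U]+\dv\Big(2\re(\nabla U\otimes\nabla\bar U)+\Big(n+\frac{n^2}2-\frac{\Delta n}2\Big)\Id\Big)=-(1+n)\nabla\cV+2\re(\bar{\mathfrak f}\nabla U)-\nabla\re(\bar{\mathfrak f}U).
\end{equation}
By (b), $\partial_t(b-az_2)=(1-a)\partial_tb+a\partial_t\varphi-z_2\partial_ta$ equals
\[
\sigma-\cV-\re(\bar{\mathfrak f}U)+O(|z|(|\mathfrak f|+\sF)),\qquad\sigma:=(1-a)(\Delta a-2a-N_1)+a\varpi+z_2(\Delta b-N_2).
\]
So the equation in (d) holds with $2\sT:=2\re(\nabla U\otimes\nabla\bar U)+(n+\frac{n^2}2-\frac{\Delta n}2+\sigma)\Id$. We have $n^2=4a^2+O_3$, $|z||N|=O_3$ and
\[
N_1=\varpi a+2\nabla\varphi\cdot\nabla z_2+z_2\Delta\varphi+|\nabla\varphi|^2+|z|^2+2a^2+O_3 .
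\]
Therefore
\begin{align*}
n+\frac{n^2}2-\frac{\Delta n}2+\sigma&=2a^2-\frac12\Delta|z|^2-a\Delta a+z_2\Delta z_2-2\nabla\varphi\cdot\nabla z_2-|\nabla\varphi|^2+O_3\\
&=\Lambda(W)-\Delta(a^2)+O_3 .
\end{align*}
As $\re(\nabla U\otimes\nabla\bar U)=\re(\nabla W\otimes\nabla\bar W)+O_3$, the proof is complete.
\end{proof}

\section{Local decay with a small loss}\label{s5}

We first put Theorem \ref{th2} in a quantitative form. For $R'\ge3R$ and $\psi=w/Q_{v_0}$, let
\[
[w]_{R'}^2:=\|w\|^2_{H^1(B_{3R})}+\int_{3R<|y|<R'}|y|^{\kappa-1}(|\nabla\psi|^2+\re^2\psi).
\]

\begin{lemma}\label{lemEhr}
For any $\eps>0$ and $R_1\ge3R$, there exist $R_2\ge R_1$ and $C>0$ such that, for any $w\in L^2(\R,H^1(B_{R_2}))\cap H^1(\R,H^{-1}(B_{R_2}))$ with $\ell_k(w)=0$ for $0\le k\le4$,
\[
\int_\R\|w\|^2_{L^2(B_{R_1})}dt\le\eps\int_\R[w]^2_{R_2}dt+C\int_\R\operatorname{dist}^2_{H^{-1}(B_{R_2})}(\partial_tw+i\cL_{v_0}w,\cZ_{v_0})\,dt .
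\]
\end{lemma}

\begin{proof}
All three integrands are real quadratic forms. By Plancherel's theorem in time, it is enough to prove the inequality for harmonic functions, with averages over a period, uniformly in the frequency. If it fails, there are harmonic functions $w_k$ of frequency $\omega_k$, with norm one in $L^2(B_{R_1})$, such that $[w_k]_k^2\le1/\eps$ and the distance in $H^{-1}(B_k)$ tends to $0$. They are bounded in $H^1_{\rm loc}$. Applying the forms $\ell_0,\dots,\ell_4$ shows that the component of $\partial_tw_k+i\cL_{v_0}w_k$ in $\cZ_{v_0}$ is bounded. Then $\omega_kw_k$ is bounded in $H^{-1}_{\rm loc}$, so $\omega_k$ is bounded. A weak limit is nonzero and satisfies the hypotheses of Theorem \ref{th2}. It therefore takes its values in $\cZ_{v_0}$, which contradicts the orthogonality conditions.
\end{proof}

\begin{proposition}\label{propnear}
If $c_0$ is small, $R$ is large and $\delta$ is small, there exists $S_0$ such that, for all $t_0\in\R$ and $S\ge S_0$,
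\[
\int_{|t-t_0|<S}\int_{|y|<3S}\la y\ra^{\kappa-1}\sE\lesssim S^{\kappa-1}\int_{|t-t_0|<2S}\int_{|y|<3S}\sE .
\]
\end{proposition}

\begin{proof}
Let $\cN_S^2:=\int_{|y|<3S}\la y\ra^{\kappa-1}\sE$ and $\mathcal F_S:=S^{\kappa-1}\int_{|y|<3S}\sE$. We work in the variable $y$, with $h=h_*\chi(r/S)$ and $\bar h=h_*1_{r<2S}$, and we consider
\[
\mathcal M(t):=\int hy\cdot p+\la a,\cK z_2\ra+\tfrac12\la n,\cK\varphi\ra .
\]
By \eqref{Kbd}, $|\mathcal M|\lesssim S\mathcal F_S$. The motion of the center contributes $O(c)\cN_S^2$ to $\mathcal M'$, with an absolute constant. Apart from this, Lemma \ref{lemstr} gives
\begin{align*}
\mathcal M'={}&B_h(W)+O(\delta)\cN_S^2+O\Big(\int_{|y|<3S}\la y\ra^\kappa\sF\sE^{1/2}\Big)\\
&+\la G_2,\cK z_2\ra-\la a,\cK G_1\ra+\la J,\nabla\cK\varphi\ra+\tfrac12\la|z|^2,\cK\partial_t\varphi\ra+\la\im(\bar U\mathfrak f),\cK\varphi\ra .
\end{align*}
Recall that $\cK\gamma'=0$. The terms with $N$, $J$ and $\varpi$ are $O(\delta)\cN_S^2$, by the first bound in \eqref{Kbd} and $|\nabla\cK\varphi|\lesssim\delta\bar h$. For the terms with $g$ and $\cV-\gamma'$ we use the same bound in \eqref{Kbd}. For the last term we use $\|\cK\varphi\|_8\lesssim\cN_S$ and H\"older's inequality. In view of \eqref{Fbd}, all the terms due to the forcing are at most
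\[
\cN_S\Big(CR^{-1/2}\cN_S+C_R\nu+C_R\|\la y\ra^{-3/4}\sd\|_{L^2(|y|<3S)}\Big).
\]
The error involving $h^\sharp$ in Lemma \ref{lemB} obeys the same bound. For any $R_1\ge3R$, we have
\[
\nu+\|\la y\ra^{-3/4}\sd\|_{L^2(|y|<3S)}\lesssim\|w\|_{L^2(B_{R_1})}+R_1^{-1/4}\cN_S .
\]
By Lemma \ref{lemstr} (a), $\cN_S^2\lesssim\int_{|y|<S}\la y\ra^{\kappa-1}e(W)+\mathcal F_S$, with an absolute constant. We choose successively $c_0$ small, $R$ large, $R_1$ large and $\delta$ small. Lemma \ref{lemB} then gives
\begin{equation}\label{virial}
\cN_S^2\lesssim\mathcal M'+\|w\|^2_{L^2(B_{R_1})}+\mathcal F_S .
\end{equation}

Let $\zeta(t):=\chi(|t-t_0|/S)$. We apply Lemma \ref{lemEhr} to $\zeta w$, with $S\ge R_2$. Outside $B_{2R}$ we have $w/Q_v=U-1$ and $\re(U-1)=\frac12(n-|U-1|^2)$. So, by \eqref{wloc}, $[w]_{R_2}\le C\cN_S$ with $C$ independent of $R_2$, provided $\delta$ is small in terms of $R_2$. By \eqref{eqw} and \eqref{wloc}, the distance from $\partial_tw+i\cL_{v_0}w$ to $\cZ_{v_0}$ is $o_{\delta\to0}(1)\cN_S$. Finally $\|\zeta'w\|^2_{L^2(B_{R_2})}\le C_{R_2}\mathcal F_S$. Hence
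\[
\int\zeta^2\|w\|^2_{L^2(B_{R_1})}\le(C\eps+o_{\delta\to0}(1))\int\zeta^2\cN_S^2+C_\eps\int_{|t-t_0|<2S}\mathcal F_S .
\]
We multiply \eqref{virial} by $\zeta^2$, integrate by parts in time, and choose $\eps$ and then $\delta$ small.
\end{proof}

We define $\cN(t)^2:=\int\la y\ra^{-1}\sE$. By \eqref{wloc} and \eqref{Fbd},
\begin{equation}\label{Nbd}
\nu+\|\sF\|_2+\|\sF\|_{8/7}\lesssim\cN,\qquad\int\la y\ra^{1/4}\sF\sE^{1/2}\lesssim\cN^2 .
\end{equation}
Since $\int\sE\lesssim1$, Proposition \ref{propnear} implies
\begin{equation}\label{Nint}
\int_{|t-t_0|<S}\cN^2\lesssim S^\kappa\qquad\text{for all }t_0\in\R,\ S\ge1 .
\end{equation}

\section{Positivity of the averaged stress tensor}\label{s6}

\subsection{An approximate convexity result}

\begin{lemma}\label{lemAiry}
Let $\cT$ be a smooth integrable field of symmetric matrices on $\R^2$. Suppose that $\cT=\cP+\cR$, with $\cR$ symmetric and locally Lipschitz, $\tr\cP\ge0$ everywhere, and $\cP\ge0$ outside a measurable set $Z$. Let $L>0$, and let $H\ge0$ be a field of symmetric matrices with $|D^kH|\le L^{-k}$ for $k\le2$. Then, for all $A\ge1$ and with $C$ absolute,
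\[
\int H:\cT\ge-C\Big(A^{-1/5}+A\frac{|Z|}{L^2}\Big)\|\cT\|_1-CA^2\big(\|\cR\|_1+L\|\dv\cT\|_1\big).
\]
\end{lemma}

\begin{proof}
By scaling and a partition of unity, we may assume that $L=1$ and that $H$ is supported in $B_1$, provided we use only norms on $B_3$. We replace $Z$ by $Z\cap B_3$. Let $\eta:=\|\cR\|_{L^1(B_3)}+\|\dv\cT\|_{L^1(B_3)}$. We normalize by $\|\cT\|_{L^1(B_3)}+\eta=1$, and we may assume $A$ large.

\step1{The Airy function.}
Let $\xi$ be the Newtonian potential of a smooth truncation of $\dv\cT$ that is supported in $B_3$ and equal to $\dv\cT$ on $B_2$. The tensor $\cT_1:=D\xi+D\xi^T-(\dv\xi)\Id$ is symmetric and trace free, $\dv\cT_1=\dv\cT$ on $B_2$, and $\|\cT_1\|_{L^1(B_2)}\lesssim\eta$. So $\cT-\cT_1=\cof D^2\Phi_0$ on $B_2$, with $\|\Phi_0\|_{W^{2,1}(B_2)}\lesssim1$. Recall that $\cof D^2\Phi_0$ and $D^2\Phi_0$ have the same eigenvalues.

Let $\Phi_1\in C^2$ be the Newtonian potential of the same truncation of $\tr\cR$. Then $\|\Phi_1\|_{W^{1,1}(B_2)}\lesssim\eta$, and $|\{|D^2\Phi_1|>1/A\}|\lesssim A\eta$ by the weak type Calder\'on-Zygmund inequality. The function $\Phi:=\Phi_0-\Phi_1$ satisfies, on $B_2$,
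\[
\Delta\Phi=\tr\cP\ge0,\qquad\|\Phi\|_{W^{1,1}}\lesssim1,\qquad D^2\Phi\ge-\frac CA\Id\ \text{ outside a set $Z'$ with }|Z'|\le|Z|+CA\eta .
\]
Moreover $\int H:\cT=\int H:\cof D^2\Phi+O(\eta)$.

\step2{The contact set.}
For $x\in B_1$, let
\[
\Phi^A(x):=\max_{|x'|\le7/4}\Big(\Phi(x')-\frac A2|x-x'|^2\Big).
\]
Since $\Phi$ is subharmonic, $\Phi\le C$ on $B_{7/4}$. Also $\Phi\ge-C$ at some point of $B(x,1/4)$. So, for $A$ large, the maximum is attained only in $B_{3/2}$. For $r\le1/4$, the mean $\Phi_r$ of $\Phi$ on balls of radius $r$ satisfies $\Phi\le\Phi_r$, $|\nabla\Phi_r|\lesssim r^{-2}$ and $\|\Phi_r-\Phi\|_{L^1}\lesssim r$ on $B_{3/2}$. Hence $\Phi\le\Phi^A\le\Phi_r+Cr^{-4}/A$, and the choice $r=A^{-1/5}$ gives
\[
\|\Phi^A-\Phi\|_{L^1(B_1)}\lesssim A^{-1/5}.
\]
The function $\Phi^A+\frac A2|x|^2$ is convex. So the distributional Hessian of $\Phi^A$ is bounded below by its pointwise Hessian, which exists almost everywhere and is at least $-A\Id$. Let $x$ be a point where it exists, and $x'$ a corresponding maximum point. Then $\Phi^A(x+\cdot)-\Phi(x'+\cdot)$ has a minimum at $0$, so $D^2\Phi^A(x)\ge D^2\Phi(x')$.

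At a maximum point we have $x=x'-\nabla\Phi(x')/A$ and $\Id-D^2\Phi(x')/A\ge0$. The trace of this matrix is at most $2$, so its determinant is at most $1$. By the area formula, the set of $x$ that have a maximum point in $Z'$ has measure at most $|Z'|$. We conclude that
\[
\int H:\cof D^2\Phi\ge\int H:\cof D^2\Phi^A-CA^{-1/5}\ge-C\big(A^{-1/5}+A|Z'|\big).\qedhere
\]
\end{proof}

\subsection{Application to the radiation}

Let $M$ be large. Let $\Pi_L$ and $\Pi_H$ be Fourier multipliers with smooth, real, radial symbols of $M\xi$, such that $\Pi_L^2+\Pi_H^2=1$, with $\Pi_L=1$ for $|\xi|\le1/M$ and $\Pi_H=1$ for $|\xi|\ge2/M$. We define
\[
W_H=a_H+ib_H:=\Pi_HW,\qquad W_L=a_L+ib_L:=\tfrac12\Pi_Ln+i\Pi_Lb .
\]
By Bernstein's inequality, $\|a_L-\Pi_La\|_{H^1}\lesssim M^{-1}$ and $\|e(W-W_H)\|_\infty\lesssim M^{-2}$. The commutators of $\Pi_L$ and $\Pi_H$ with a Lipschitz function $\xi$ have norm $O(M\|\nabla\xi\|_\infty)$ on $L^2$. Thus, for any quadratic form $\mathcal Q$ in $(a,\nabla a,\nabla b)$ with constant coefficients,
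\begin{equation}\label{split}
\Big|\int\xi\,\big(\mathcal Q(W)-\mathcal Q(W_L)-\mathcal Q(W_H)\big)\Big|\lesssim M\|\nabla\xi\|_\infty+M^{-1}\|\xi\|_\infty .
\end{equation}
By Lemma \ref{lemstr} (b) and (c), $W_L$ solves \eqref{lin} with the source
\begin{equation}\label{GL}
G_1^L=\Pi_L\big(N_1+\tfrac12(\Delta-2)|z|^2\big)+\Pi_L(\cV+g_1),\qquad G_2^L=-\dv\Pi_LJ+\Pi_L\im(\bar U\mathfrak f).
\end{equation}

\begin{proposition}\label{propflat}
Let $\tau:=M^{11/5}$, and let $I$ be an interval with $\tau/2\le|I|\le\tau$ and $\int_I\cN^2\le M^{-10}$. Let $H(x)$ be symmetric and $\lambda(x)\ge0$, with $H\ge\lambda\Id$ and $|D^kH|+|D^k\lambda|\lesssim\tau^{-k}$ for $k\le2$. If $\delta$ is small, then
\[
\int_I\int H:(\sT-T(W_L))\ge\frac14\int_I\int\lambda\,e(W_H)-C\tau M^{-1/750}.
\]
\end{proposition}

\begin{proof}
Let $\beta:=1/50$, $\ell:=M^{1+\beta}$ and $L:=\tau M^{-\beta}$. For a density $\mathcal Q(t,x)$, write $\{\mathcal Q\}:=K_\ell*\int_I\mathcal Q\,dt$. We call \emph{negligible} a locally Lipschitz function of $x$ whose $L^1$ norm is $O(\tau M^{-\beta})$. Note that $\int_I\cN\le M^{-3}$. We study
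\[
\cT:=\{\sT-T(W_L)\},\qquad\|\cT\|_1\lesssim\tau .
\]

\step1{Proof of $\|\dv\cT\|_1\lesssim1$.}
By \eqref{GL} and \eqref{Nbd}, the pair $(a_L,\nabla b_L)$ solves the acoustic system
\[
\partial_ta_L+\dv\nabla b_L=G_2^L,\qquad\partial_t\nabla b_L+2\nabla a_L=\nabla\Delta a_L-\nabla G_1^L,
\]
with a right-hand side that is $O(M^{-2}+\cN)$ in $L^2$. Its frequencies are $O(1/M)$. We use the Strichartz estimate $\dot H^{3/5}\to L^5_tL^{10}_x$ for the planar wave equation \cite{KT}, together with Bernstein's inequality. On any subinterval of $I$ of length $M^2$, it gives $\|(a_L,\nabla b_L)\|_{L^5_tL^\infty_x}\lesssim M^{-4/5}$. By H\"older's inequality in time,
\[
\int_I\|(a_L,\nabla b_L)\|_\infty\,dt\lesssim\tau M^{-6/5}=M .
\]
The parts of $G_2^L$ and $\nabla G_1^L$ that are not due to the forcing are $O(1/M)$ in $L^1$. So the right-hand side of \eqref{linmom} for $W_L$ is $O(1)$ in $L^1(I\times\R^2)$. The claim follows from \eqref{linmom} and Lemma \ref{lemstr} (d), since $p$ and $a_L\nabla b_L$ are bounded in $L^1$.

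\step2{Proof that $\{\Lambda(W_H)\}=\{O_3\}$ up to a negligible term.}
Let $b':=\Pi_H^2b$ and $\varphi':=\varphi-\Pi_L^2b=b'-z_2$. Both are $O(M)$ in $L^2$, so $\vartheta:=az_2+\frac12n\varphi'$ is $O(M)$ in $L^1$. We have
\[
\partial_t\vartheta=z_2\partial_ta+\tfrac12\varphi'\partial_tn+a\partial_tb'+\tfrac12|z|^2\partial_t\varphi' .
\]
Let $\xi=K_\ell*\xi_0$ with $\|\xi_0\|_\infty\le1$, so that $|\nabla\xi|\lesssim1/\ell$. By Lemma \ref{lemstr},
\begin{align*}
\frac d{dt}\int\xi\vartheta={}&-\int\xi\,\big(2a\,\Pi_H^2a+\nabla a\cdot\nabla\Pi_H^2a-\nabla b\cdot\nabla\Pi_H^2b\big)\\
&+\int\xi\,\big(N_2z_2-aN_1+J\cdot\nabla\varphi+\tfrac12|z|^2\varpi\big)+O\Big(\frac M\ell+\frac1M+M\cN\Big).
\end{align*}
The error $M/\ell$ comes from the terms with $\nabla\xi$. The error $1/M$ comes from the cubic terms with a factor of the form $\Pi_L^2(\cdot)$. The error $M\cN$ comes from the forcing; the constant $\gamma'$ cancels in $\partial_tb'$ and in $\partial_t\varphi'$. The first integral is $\int\xi\Lambda(W_H)+O(M/\ell)$, and the second bracket is $O_3$. We integrate over $I$ and conclude by duality.

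Let $\mathcal S:=\{\re(\nabla W_H\otimes\nabla\overline{W_H})\}\ge0$. Lemma \ref{lemstr} (d), estimate \eqref{split} and this step show that
\begin{equation}\label{TS}
\cT=\mathcal S+\{O_3\}+\text{negligible}.
\end{equation}

\step3{The cubic terms live on a small set.}
Divide the plane into unit squares. A square is \emph{bad} at time $t$ if $\sd(t,\cdot)\ge M^{-\beta}$ somewhere on it. Since $\sd^2\lesssim\sE$, there are $O(M^{2\beta})$ bad squares at each time, and this remains true with the threshold $M^{-\beta}/2$. The norms of $U$ in $H^1$ and of $\partial_tU$ in $H^{-1}$ on balls of radius $3$ are uniformly bounded. By interpolation, $|\sd(t,x)-\sd(t',x)|\lesssim|t-t'|^{1/2}$. Sampling $I$ with a step of order $M^{-2\beta}$, we see that only $O(\tau M^{4\beta})$ squares are bad at some time of $I$. The $\ell$-neighbourhood $Z$ of their union satisfies
\[
|Z|L^{-2}\lesssim\tau M^{4\beta}\ell^2L^{-2}=M^{8\beta-1/5}=M^{-2\beta}.
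\]
In a term $\{O_3\}$, the squares that are not bad give a negligible contribution. The contribution of the bad ones is supported in $Z$. To estimate it, we use $\sd\lesssim\delta$ and $\sE\lesssim\la\cdot\ra^{-10}*e(W_H)+M^{-2}$. The term $M^{-2}$ is negligible because there are few bad squares at each time. Averages at unit scale change $\{\cdot\}$ by $O(\tau/\ell)$ in $L^1$. So this contribution is bounded by $C\delta\{e(W_H)\}$ plus a negligible function, with $C$ absolute.

\step4{Conclusion.}
We have $2a_H^2\le\Lambda(W_H)+|\nabla W_H|^2$. For small $\delta$, steps 2 and 3 therefore give $\{e(W_H)\}\le2\tr\mathcal S+\text{negligible}$. By \eqref{TS}, we can write $\cT=\mathcal S+\mathcal C+\text{negligible}$, where $\mathcal C$ is symmetric, supported in $Z$, and has operator norm at most $\frac18\tr\mathcal S+\varrho$ with $\varrho\ge0$ negligible. Let $\cP:=\mathcal S+\mathcal C+\varrho\Id$. Then $\cR:=\cT-\cP$ is negligible, $\cP\ge0$ outside $Z$, and $\tr\cP\ge\frac34\tr\mathcal S$ everywhere.

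We apply Lemma \ref{lemAiry} to $H-\lambda\Id$ with $A=M^{\beta/3}$, and obtain
\[
\int H:\cT\ge\int\lambda\tr\cT-C\tau M^{-\beta/15}\ge\frac14\int\lambda\,\{e(W_H)\}-C\tau M^{-\beta/15}.
\]
Removing the convolution with $K_\ell$ costs $O(\ell)$.
\end{proof}

\section{End of the proof of Theorem \ref{th1}}\label{s7}

\subsection{A monotonicity formula}

Let $\alpha:=1/15000>\kappa$, and let $\mu>0$ be a small absolute constant. For $t_0\in\R$ and $S$ large, we define
\[
\rho(t):=S+\mu|t-t_0|,\qquad\cD(t_0,S):=\int_{t_0-S}^{+\infty}\frac1{\rho(t)}\int_{|y|<\rho(t)/4}\sE\,dx\,dt .
\]

\begin{proposition}\label{propfar}
If $\mu$, then $c_0$, then $\delta$ are small, we have for all large $S$
\[
\sup_{t_0}\cD(t_0,S)\lesssim1,\qquad\limsup_{t_0\to+\infty}\cD(t_0,S)\lesssim S^{-\alpha}.
\]
\end{proposition}

\begin{proof}
We put the origin at $X(t_0)$, so that $|X(t)|\le2c\rho/\mu\le\rho/4$. On the \emph{block} of times where $2^kS\le\rho(t)<2^{k+1}S$, which has length $O(\rho)$, we define $W_L$ and $W_H$ with $M=(2^kS)^{1/20}$. We take $h=h_{\rho(t)}$ and
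\[
Y:=hx+Y_1,\qquad Y_1:=-\chi(4|x|/\rho)\,h(|X|)X,\qquad\cG(t):=\int Y\cdot p+\la a_L,\cK b_L\ra .
\]
By \eqref{Kbd}, $|\cG|\lesssim1$. The field $Y$ vanishes at $X(t)$, so $|Y|+|DY|\lesssim(\la y\ra/\rho)^{1/4}$. We call \emph{error} a quantity whose total size on a block is $O(\rho^{-\alpha})$. The sum of the errors over all blocks is $O(S^{-\alpha})$.

\step1{The derivative of $\cG$.}
By \eqref{Kbd},
\begin{equation}\label{Kfar}
\|\cK b\|_2+\rho^{3/4}\|\cK b\|_8+\rho\|\nabla\cK b\|_2\lesssim\|\nabla b\|_2,\qquad\|\cK b\|_2\lesssim\|hb\|_2\lesssim\rho^{-1}\|b\|_2 .
\end{equation}
When $M$ changes, $a_L$ changes by the divergence of a field of size $O(M)$ in $L^2$, and $b_L$ changes by $O(M)$ in $L^2$. So the jumps of $\cG$ are $O(M/\rho)$, which is an error.

Inside a block, we differentiate with Lemma \ref{lemstr} (d) and equation \eqref{lin} for $W_L$. By \eqref{Nbd}, the terms $F_1,F_2$ contribute $O(\rho^{-1/4}\cN^2)$. By \eqref{GL} and \eqref{Kfar},
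\[
|\la G_2^L,\cK b_L\ra|+|\la a_L,\cK G_1^L\ra|\lesssim\frac1{M\rho}+\rho^{-3/4}\cN .
\]
These are errors by \eqref{Nint}. Next, with absolute constants,
\[
|\partial_th|\le\frac\mu\rho f_\rho',\qquad|\partial_tY|+|DY_1|\lesssim\Big(\mu+\frac c\mu\Big)f_\rho' .
\]
For the term $\la a_L,(\partial_t\cK)b_L\ra$ we use the last formula in \eqref{Kform} and the inequalities of Wirtinger and Hardy, since $f_\rho'$ is nonincreasing and supported in $\{r\le\rho\}$. By Lemma \ref{lemstr} (a) and \eqref{split}, the quantities $\int f_\rho'\sE$ and $\int f_\rho'(e(W_L)+e(W_H))$ are comparable, with absolute constants, up to errors. The term $\Delta(a^2)$ in $DY_1:\sT$ is an error. We obtain
\begin{equation}\label{Gprime}
\cG'=\int D(hx):(\sT-T(W_L))+B_h(W_L)+O\Big(\mu+\frac c\mu\Big)\int f_\rho'\sE+\text{errors},
\end{equation}
where the constant in $O(\cdot)$ is absolute.

\step2{Monotonicity.}
By Lemma \ref{lemB}, $B_h(W_L)\ge\frac12\int f_\rho'e(W_L)-C\rho^{-2}$. For the first term of \eqref{Gprime}, we cut the block into intervals $I$ of length between $\tau/2$ and $\tau=M^{11/5}$. By \eqref{Nint}, at most $O(M^{10}\rho^\kappa)$ of them satisfy $\int_I\cN^2>M^{-10}$. Each of these contributes $O(\tau/\rho)$, and the total $O(\rho^{0.61+\kappa-1})$ is an error. On each of the other intervals we freeze $\rho$, which again produces an error, and we apply Proposition \ref{propflat} with $H=\rho D(hx)$ and $\lambda=\rho f_\rho'$. Since $M^{-1/750}\simeq\rho^{-\alpha}$, the first term of \eqref{Gprime} is bounded below, after integration in time, by $\frac14\iint f_\rho'e(W_H)$ up to errors.

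We choose $\mu$ and then $c_0$ small enough to absorb the third term. For all $s>0$, this gives
\begin{equation}\label{mono}
\int_{t_0-s}^{t_0+s}\frac1\rho\int_{|y|<\rho/4}\sE\lesssim\cG(t_0+s)-\cG(t_0-s)+S^{-\alpha}.
\end{equation}
The first claim follows. In particular,
\begin{equation}\label{cone}
\int_1^{+\infty}\frac{dt}t\int_{|y|<\mu t/4}\sE<+\infty .
\end{equation}

\step3{The limit $t_0\to+\infty$.}
Fix $S$ and $0<\eps<1/2$, and let $s=\eps t_0$. For $t\ge t_0+s$ and $t_0$ large, we have $\mu\eps t/2\le\rho(t)\le\mu t$. By \eqref{cone}, the part of $\cD(t_0,S)$ where $t\ge t_0+s$ tends to $0$ as $t_0\to+\infty$.

At the two times $t_0\pm s$, the functions $\rho$ and $M$ take the same values $\rho_*$ and $M_*$. So the increment of $\cG$ in \eqref{mono} is also the increment of the functional $\cG_*$ defined with the constant parameters $\rho_*,M_*$. The computation of step 1 applies to $\cG_*$. With the upper bound of Lemma \ref{lemB} and \eqref{split}, it gives $|\cG_*'|\lesssim\int h_{\rho_*}\sE$, up to errors of total size $O(\rho_*^{-\alpha})$ on $[t_0-s,t_0+s]$. On this interval, $h_{\rho_*}\lesssim1/(\eps t_0)$ everywhere, and $h_{\rho_*}\lesssim1/t_0$ where $|y|\ge\mu t/4$. Hence
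\[
\cG(t_0+s)-\cG(t_0-s)\lesssim\frac1{\eps t_0}\int_{t_0/2}^{2t_0}\int_{|y|<\mu t/4}\sE+\eps+\rho_*^{-\alpha}.
\]
By \eqref{cone} and \eqref{mono}, $\limsup_{t_0\to\infty}\cD(t_0,S)\lesssim S^{-\alpha}+\eps$. We let $\eps\to0$.
\end{proof}

\subsection{Convergence to the family of travelling waves}

We apply Proposition \ref{propnear} at scale $S/12$, and then Proposition \ref{propfar}:
\[
\limsup_{t_0\to+\infty}\int_{t_0}^{t_0+1}\cN^2\lesssim S^\kappa\limsup_{t_0\to+\infty}\cD(t_0,S)+S^{-1}\lesssim S^{\kappa-\alpha}.
\]
Since $\kappa<\alpha$ and $S$ is arbitrarily large,
\begin{equation}\label{locdec}
\int_{t_0}^{t_0+1}\cN^2\to0\qquad\text{as }t_0\to+\infty .
\end{equation}
By \eqref{wloc}, $\int_{t_0}^{t_0+1}\|w\|^2_{H^1(B_{R'})}\to0$ for all $R'$. The function $w$ is bounded in $H^1_{\rm loc}$, and it is Lipschitz in time with values in $H^{-1}_{\rm loc}$ by \eqref{eqw}. So $w(t)\to0$ in $L^p_{\rm loc}$ for all $p<\infty$. By \eqref{modbd}, the functions $\gamma'$, $X'-v$ and $v'$ tend to $0$.

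\subsection{Convergence of the velocity}

Let $P(v):=\int\im((\overline{Q_v}-1)\nabla Q_v)$. By Theorem \ref{thCP}, $P(v)=2P_2(|v|)v/|v|$, so $P$ is a diffeomorphism near $v_0$. With $\rho$ as above and $S$ large, we define the localized impulse
\[
I_k(t):=\int j[u]\cdot\nabla^\perp\xi_k,\qquad\xi_k:=y_k\,\chi(10|y|/\rho(t)),\qquad k=1,2 .
\]
We write $Q=Q_{v(t)}(y)$. For $|y|\ge2R$ we have $j[u]=|Q|^2j[U]+|U|^2j[Q]$. Using \eqref{wloc} in the inner region, we get
\[
j[u]=j[Q]+j[U]+\mathfrak r,\qquad\|\mathfrak r\|_1\lesssim\cN,\qquad\|\mathfrak r\|_{L^1(B(x,1))}\lesssim\la y\ra^{-1.9}\sE^{1/2}\ \text{ for }|y|\ge3R .
\]
Up to gradients, $j[U]$ equals $2p$ and $j[Q]$ equals $\im((\bar Q-1)\nabla Q)=O(\la y\ra^{-2.8})$. Gradients do not contribute against a compactly supported divergence free field. Therefore
\begin{equation}\label{Ival}
|I_k(t)-P(v(t))\cdot e_k^\perp|\lesssim\rho^{-0.8}+\cN(t)+\int_{|y|<\rho/4}\sE .
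\end{equation}
We now use \eqref{momU} for $u$, without forcing. The scalar part of the stress tensor disappears:
\[
I_k'=2\int D\nabla^\perp\xi_k:\re(\nabla u\otimes\nabla\bar u)+\int j[u]\cdot\nabla^\perp\partial_t\xi_k .
\]
Both $D\nabla^\perp\xi_k$ and $\nabla^\perp\partial_t\xi_k$ are $O(1/\rho)$ and supported in $\{\rho/10\le|y|\le\rho/5\}$. There $|\nabla u|\lesssim|\nabla U|+\rho^{-1.9}|U|$. With the above decomposition of $j[u]$, we obtain
\begin{equation}\label{Ider}
|I_k'|\lesssim\frac1\rho\int_{|y|<\rho/4}\sE+\rho^{-1.8}.
\end{equation}
By \eqref{cone}, there are times $t_m\to+\infty$ at which $\int_{|y|<\mu t_m/4}\sE\to0$, hence $\cN(t_m)\to0$. We may assume that $v(t_m)\to v_+$, with $|v_+-v_0|\le\delta$. Let $t_0\ge S/\mu$, so that $\rho(t)\le\mu t$ for $t\ge t_0$. We integrate \eqref{Ider} from $t\ge t_0$ to $t_m$, use \eqref{Ival} at both ends, and let $m\to\infty$:
\[
|P(v(t))-P(v_+)|\lesssim\cD(t_0,S)+S^{-0.8}+\cN(t)+\int_{|y|<\rho(t)/4}\sE .
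\]
We average over $t\in[t_0,t_0+1]$. By \eqref{locdec}, Proposition \ref{propfar} and $v'\to0$,
\[
\limsup_{t_0\to+\infty}|P(v(t_0))-P(v_+)|\lesssim S^{-\alpha}.
\]
Letting $S\to\infty$, we conclude that $v(t)\to v_+$.

We have $\tilde u=Q_{v(t)}+w$, and $\nabla\tilde u$ and $1-|\tilde u|^2$ are bounded in $L^2$. So (i), (ii) and the first part of (iii) are proved. For $|y|\ge2R$,
\[
|\nabla w|^2+(|\tilde u|^2-|Q_v|^2)^2\lesssim|\nabla U|^2+n^2+|U-1|^2|\nabla Q_v|^2 ,
\]
and the integral of the last term over $\{|y|>R'\}$ is $O(1/R')$, uniformly in time. The second part of (iii), with $\mu_0=\mu/4$, follows from \eqref{cone}, the first part of (iii), and the continuity of $v\mapsto(\nabla Q_v,1-|Q_v|^2)$ in $L^2$. This concludes the proof of Theorem \ref{th1}.\qed

\end{document}
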